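\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{pro}{Proposition}
\newtheorem{lem}{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\n}{\noindent}
\newcommand{\vp}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ovl}{\overline}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rmin}{\operatorname{min}^*}

\begin{document}

\begin{center}
PLURISUBHARMONIC DEFINING FUNCTIONS, STEIN NEIGHBORHOOD BASES, AND FAILURE OF
MERGELYAN APPROXIMATION
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{.4in}

\n {\bf Abstract.} For every finite $k$, we construct a bounded pseudoconvex
domain with $C^k$ boundary that has a plurisubharmonic defining function and a
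polynomially convex closure, but on which Mergelyan approximation fails, even
for a holomorphic function of class $C^k$ up to the boundary. A variant of the
construction solves the Gleason problem in the negative, on a domain with the
same geometric properties.\vspace{.4in}

The question studied here is whether a pseudoconvex domain with differentiable
boundary has the Mergelyan property as soon as its closure has a Stein
neighborhood basis. We show that the answer is no in every finite
differentiability class. It remains no when the domain has a plurisubharmonic
defining function.

For a bounded domain $\Omega\subset\C^n$, denote by $A^k(\Omega)$ the
holomorphic functions on $\Omega$ that belong to $C^k(\ovl\Omega)$, and let
$A(\Omega)=A^0(\Omega)$. One says that $\Omega$ has the {\em Mergelyan
property\/} if the functions holomorphic near $\ovl\Omega$ are uniformly dense
in $A(\Omega)$. Strictly pseudoconvex domains have it, by work of Henkin,
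Kerzman, and Lieb, and Forn\ae ss showed that a $C^2$ boundary suffices for
this. Diederich and Forn\ae ss [\ref{D-F}] found a smooth pseudoconvex domain
that does not; its closure has no Stein neighborhood basis. It has been
conjectured that for smoothly bounded pseudoconvex domains this is the only
obstruction (see [\ref{L}]). We refer to the surveys [\ref{F-F-W}] and
[\ref{L}] for the history.

Forn\ae ss and Nagel [\ref{F-N}] obtained the Mergelyan property when there is
a holomorphic vector field transverse to the boundary near the weakly
pseudoconvex points. Straube and Sucheston [\ref{S-S}] showed that suitable
weakenings of three conditions from the theory of the $\db$-Neumann problem
(a plurisubharmonic defining function, good vector fields, exactness of
D'Angelo's one-form) are equivalent to each other and to the existence of
approximately holomorphic conjugate normals. For a class of domains in $\C^2$,
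they passed from conjugate normals to a transverse holomorphic field, and so to
approximation. That step uses {\em uniform $H$-convexity\/} of the weakly
pseudoconvex set. A compact set has this property if, for some $C$ and all small
$\delta$, there is a pseudoconvex open set between its $\delta$-neighborhood and
its $C\delta$-neighborhood. Our theorem shows that some additional hypothesis
is unavoidable for boundaries of class $C^k$, even if one starts from a
defining function that is actually plurisubharmonic.

Sup-norm estimates for $\db$ are known to fail on smooth pseudoconvex domains
(Sibony [\ref{Si}]; see Du [\ref{Du}] for finite type). This by itself does not
prevent approximation. For example, the domains in [\ref{Du}] are contracted by
weighted dilations, and so have the Mergelyan property. To our knowledge, no
domain with $C^1$ boundary and a Stein neighborhood basis was known to lack the
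property.

\begin{thm}
Let $k\ge2$ be an integer. There exist $n$ and a bounded domain
$\Omega\subset\C^n$ with $C^k$ boundary such that:
\begin{itemize}
\item[(i)] $\Omega$ has a $C^k$ defining function that is plurisubharmonic in a
neighborhood of $\ovl\Omega$; outside a complex subspace of codimension two,
$b\Omega$ is $C^\infty$ and strictly pseudoconvex;
\item[(ii)] $\ovl\Omega$ is polynomially convex and uniformly $H$-convex;
\item[(iii)] some $F\in A^k(\Omega)$ is not a uniform limit on $\ovl\Omega$ of
functions in $A^\infty(\Omega)$. In particular, $\Omega$ does not have the
Mergelyan property.
\end{itemize}
\end{thm}

\begin{rem}
The dimension has to grow with $k$. Indeed, H\"ormander's estimates on the
neighborhoods in (ii) show that functions in $A^{n+1}(\Omega)$ can be
approximated (the method of [\ref{H-W}]), so (iii) forces $n\ge k$. We do not
settle the conjecture for $C^\infty$ boundaries. The function $\theta$ below
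imitates Whitney's function that is not constant on a connected set of critical
points [\ref{Wh}], and Sard's theorem excludes that behavior in the class
$C^\infty$. Note also that $F$ is {\em locally\/} a uniform limit of
polynomials, by translation. So the polynomials on $\ovl\Omega$ generate a
nonlocal algebra in the sense of Kallin [\ref{Ka}].
\end{rem}

\bigskip

Here is the plan of the proof. A polynomial dynamical system provides a complex
surface $M$ with a very rough boundary $K$, and a $C^k$ function $\sigma$ that
winds along a doubled copy of $K$, although $\db\sigma$ and $\partial\db\sigma$
vanish there. Over $K$, the normal to $b\Omega$ will be given by $\sigma$. In
$M\times\C^*\times\C^m$ we place a variety that approaches $K$ as the coordinate
$x\in\C^*$ tends to zero, and we shape $\Omega$ so that a holomorphic function
can peak along a part of it. The residue form of the variety gives a functional
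that detects this function and annihilates smooth ones. The functional is
bounded in the sup-norm because the residue form is as small as $|x|^{m/2}$
where the variety is cut off, while the exponents that govern the smoothness of
$b\Omega$ do not depend on $m$.

Several ingredients are borrowed. The map $P$ below is modeled on McMullen's
maps whose Julia sets are Cantor sets of circles [\ref{Mc}]. Gaining
differentiability at the cost of dimension is the idea of snowflake embeddings
[\ref{As}]. Sums of square roots appear in Wermer's hull [\ref{We}]. Cutting off
a singular function and obstructing its holomorphic corrections goes back to
[\ref{Si}].

The constants are chosen in the following order: $R,\vp,r$ (absolute); $S$
(depending only on $k$); $a$; $L$; $m$; $C_1,C_2$; $j_0$; $\ell,N$. Implicit
constants in $\lesssim$ and $O(\cdot)$ may depend on these choices, and
estimates are understood on bounded sets. For a plurisubharmonic function $v$,
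we write $[v]_\delta$ for its convolution with a standard radial mollifier of
radius $\delta$. This function is smooth and plurisubharmonic, and lies between
$v$ and the supremum of $v$ over balls of radius $\delta$.

\bigskip

We start with the dynamical system. For $z\in\C^2$, set
\[
P(z)=(z_1^6+z_2^6,\ 2000\,z_1^3z_2^3),\qquad
\zeta(z)=|z_2/z_1|\in[0,\infty]\quad(z\ne0).
\]
Then $P$ vanishes only at $0$. Moreover, $\zeta(P(z))\ge200$ if
$1/2\le\zeta(z)\le2$, and $\zeta(P(z))\le1/200$ if $\zeta(z)\le1/100$ or
$\zeta(z)\ge100$. Fix $R\ge4$ with $|P(z)|>2|z|$ for $|z|\ge R/2$. Fix
$\vp\le1/32$ so small that $|P(z)|\le|z|^5$ and $\|DP(z)\|\le1/4$ for
$|z|\le2\vp$, and that $\gamma(z)=3+\log\frac{4R^2+1}{|z|^2+\vp^8}$ satisfies
\begin{equation}\label{gam}
\gamma(z')>2\gamma(z)+2\qquad\text{if }|z'|\le\vp^4,\quad\vp/2\le|z|\le\vp .
\end{equation}
Modify $\gamma$ for $|z|>2R$ so that it is smooth, bounded, and at least $3$.
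Then fix $r>0$ with $2rR<\vp^4$, so small that for $\vp/2\le|z|\le2R$ and
$|z'|\le2R$, the point $z''=P(z)+rz'$ is nonzero and
\begin{equation}\label{rat}
\zeta(z'')>100\ \text{ if }\zeta(z)\in[\tfrac12,2],\qquad
\zeta(z'')<\tfrac1{100}\ \text{ if }\zeta(z)\notin(\tfrac1{100},100).
\end{equation}

For $L\ge2$ and $y=(Y_0,\dots,Y_{L-1})\in(\C^2)^L$, the recursion
\begin{equation}\label{rec}
Y_{j+1}=P(Y_j)+rY_{j+L},\qquad j\ge0,
\end{equation}
solved for $Y_{j+L}$, defines polynomial maps $Y_j(y)$. From now on,
$z=(z_1,z_2)$ stands for $Y_0$. The map $f=(Y_1,\dots,Y_L)$ is proper and at
most $36$ to one, and $Y_j\circ f=Y_{j+1}$. Let $C_0\ge7$ be such that $rC_0-1$
is a Lipschitz constant for $P$ on $\{|z|\le2R+1\}$, and put
$\Lambda=C_0^{1/(L-1)}$. The purpose of the delay $L$ is to make $\Lambda$ close
to $1$. We require, to begin with, that
\begin{equation}\label{lam}
\Lambda^{2k+6}\le\sqrt2 .
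\end{equation}
Induction in (\ref{rec}) gives $\log^+|Y_j|\lesssim\Lambda^j$. It also shows
that if $|Y_i(y)|\le2R$ for $i\le j$, then
\begin{equation}\label{lip}
|Y_i(y')-Y_i(y)|\le\Lambda^i|y'-y|\qquad
\text{for }i\le j,\quad|y'-y|\le\Lambda^{-j}.
\end{equation}
By Cauchy's estimates, the derivatives of order $\mu$ of these $Y_i$ are then
$O(\Lambda^{\mu j})$ at $y$.

Let $B$ be the set of $y$ with bounded orbit. For $y\in B$, (\ref{rec}) gives
$\sup|P(Y_j)|\le2\sup|Y_j|$, whence $\sup|Y_j|\le R/2$. So $B$ is compact. Let
$\nu^*(y)\le\infty$ be the least $j$ with $|Y_j|\ge R$. If
$|Y_j|\le\delta\le\vp$, then
\begin{equation}\label{att}
|Y_i|\le\delta^{4^{i-j}}+R(2r)^\mu\qquad
\text{whenever }i\ge j,\ \mu\ge0,\ i+\mu L<\nu^* .
\end{equation}
This is trivial for $\mu=0$ and for $i=j$. In general, use induction on $\mu$,
and for fixed $\mu$ on $i$. If $s$ and $s'$ are the two terms on the right, then
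$|P(Y_i)|\le16(s^5+s'^5)\le(s^4+s')/2$ and $r|Y_{i+L}|\le(s^4+s')/2$, as needed.
In particular, $|Y_i|\le\delta^{4^{i-j}}$ when $y\in B$.

Consequently, the contraction principle, applied to (\ref{rec}) on sequences
bounded by $\vp$, shows that $M_0=\{y\in B:|Y_0|<\vp\}$ is a holomorphic graph
over $\{|z|<\vp\}$. The set $M_j=f^{-j}(M_0)=\{y\in B:|Y_j|<\vp\}$ is therefore
an analytic subset of $\{|Y_j|<\vp\}$ of pure dimension two. The map $Y_j$ takes
it properly, and at most $36^j$ to one, onto a ball. Put
\[
M=\bigcup_jM_j,\qquad K=B\setminus M .
\]
Integrals over $M$ are taken over its regular part; Stokes' theorem holds for
compactly supported forms, by Lelong's theorem. Insert cutoff functions of
$|Y_j|$ and integrate by parts twice, using that $y$ is bounded on $M$. This
yields
\begin{equation}\label{vol}
\int_{M\cap\{|Y_j|\le\vp/2\}}(i\partial\db|y|^2)^2\lesssim
\int_{M_j}(i\partial\db|Y_j|^2)^2\lesssim36^j .
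\end{equation}

Let $\Sigma=\{|Y_0|>\vp,\ |Y_i|<R\text{ for }i\le L\}$, and let $\nu(y)$ be the
least $j\ge0$ with $f^j(y)\notin\Sigma$. Then $\nu$ is lower semicontinuous, and
$K=\{\nu=\infty\}$ is a compact subset of $\Sigma$ with $f(K)\subset K$. Since a
bounded orbit that stays away from $z=0$ lies in $K$, every neighborhood of $K$
contains $\{\nu\ge j\}$ for large $j$. By (\ref{lip}),
$\Lambda^{-\nu(y)}\lesssim\dist(y,K)$. Choose smooth cutoff functions with
values in $[0,1]$ as follows: $\chi_0=1$ on $\Sigma$, with support in
$\{|Y_0|>\vp/2,\ |Y_i|<2R\text{ for }i\le L\}$; $\chi_1=1$ near $K$, with
support in $\Sigma$; and $\alpha$, a function of $\zeta(z)$, equal to $1$ for
$\zeta\le1/2$ and to $0$ for $\zeta\ge2$.

\bigskip

We attach three functions $\theta$, $d$, and $u$ to this system. The first is
the bounded solution of
\[
\theta=\chi_0\cdot\big(1-\alpha+(\alpha-\tfrac12)\,\theta\circ f\big).
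\]
Iteration gives a series whose $j$-th term has $C^k$ norm
$O(2^{-j}(j+1)^k\Lambda^{kj})$, by (\ref{lip}). So $\theta\in C^k$. By
(\ref{rat}), $\theta=0$ where $\zeta(z)<1/100$, and hence $\theta=\chi_0$ where
$\zeta(z)>100$. Thus
\begin{equation}\label{ends}
\theta=1-\alpha\in\{0,1\}\quad\text{on the part of $\Sigma$ where }
\zeta(z)\notin[\tfrac1{100},100].
\end{equation}
Suppose $\nu(y)\ge2$. Then either $\alpha$ is identically $0$ or $1$ near $y$,
or $\theta\circ f=1$ near $y$, by (\ref{rat}) and (\ref{ends}). In both cases,
$\theta=\text{const}\pm\frac12\theta\circ f$ near $y$. Repeating this along the
orbit, we find
$|\nabla\theta|+|\nabla^2\theta|\lesssim(\Lambda^2/2)^\nu\le2^{-\nu/2}$. With a
new variable $t\in\C$, put
\[
\sigma(y,t)=\cos\pi\theta+i\,t\,\chi_1\frac{\sin\pi\theta}{z_1z_2}.
\]
By (\ref{ends}), $\sigma\in C^k$ and
\begin{equation}\label{sig}
|\db\sigma|+|\partial\db\sigma|\lesssim2^{-\nu/2}.
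\end{equation}
Where $\chi_1=1$ and $t=\pm z_1z_2$, we have $\sigma=e^{\pm i\pi\theta}$.

Next, let $\rmin$ be a regularized minimum of two real numbers. It is smooth and
concave, has partial derivatives in $[0,1]$, lies between $\min-1$ and $\min$,
and equals $\min$ when the arguments differ by at least $1$. By the contraction
principle, there is a unique bounded function $D\ge0$ with
\[
D=\chi_0\,\rmin\big(\gamma(z),\tfrac12D\circ f\big)+(1-\chi_0)\gamma(z).
\]
Orbits outside $K$ leave the support of $\chi_0$, so $D$ is smooth and positive
off $K$. On $\Sigma$ we have $D\le\frac12D\circ f$, so $D\lesssim2^{-\nu}$.
Hence there is $j_1$ such that $D=\frac12D\circ f$ where $\nu\ge j_1$. Near a
point where $\nu=j_1+j$, we therefore have $D=2^{-j}D\circ f^j$, and $f^j$ maps
that point into a fixed compact set disjoint from $K$. It follows that
$d=\sqrt D$ satisfies
\begin{equation}\label{d}
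d\approx2^{-\nu/2},\qquad
|\nabla^\mu d|\lesssim2^{-\nu/2}\Lambda^{\mu\nu}\quad\text{off }K.
\end{equation}
For $\mu\le k$, the last quantity is $O(\dist(y,K)^2)$, by (\ref{lam}). So
$d\in C^k$, and $d$ vanishes on $K$ together with its derivatives.

We claim that $-D$ is plurisubharmonic near any $y\notin K$ with
$\nu^*(y)>\nu(y)+L$. Indeed, for $j=\nu(y)$ we then have $|Y_j|\le\vp$ and
$|Y_{j+1}|<\vp^4$. Thus $D=\gamma(z)$ near $f^{j+1}(y)$. The same holds near
$f^j(y)$, either because $\chi_0=0$ there or by (\ref{gam}). Going back along
the orbit, where $\chi_0=1$, we obtain the claim from the plurisubharmonicity of
$-\gamma$ and the properties of $\rmin$.

The third function is
\[
u=\sum_{j\ge0}\Lambda^{-(k+2)j}\Big[\log^+\frac{4|Y_j|}{3R}\Big]_{\Lambda^{-j}}.
\]
Its $j$-th term has $C^k$ norm $O(\Lambda^{-j})$, so $u$ is plurisubharmonic and
of class $C^k$. It vanishes on $B$, by (\ref{lip}), and
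\begin{equation}\label{u}
u\ge\log(4/3)\,\Lambda^{-(k+2)\nu^*}.
\end{equation}
Combining the claim with (\ref{lam}), (\ref{d}), and (\ref{u}), we have at every
point the alternative
\begin{equation}\label{alt}
d>0\text{ and }i\partial\db(-d^2)\ge0,\qquad\text{or}\qquad
d+|\nabla d|+|\nabla^2d|\lesssim u^2 .
\end{equation}

\bigskip

We come to the variety, and to a plurisubharmonic function that isolates part
of it. For a large integer $a$, set
\[
q=4a(k+2),\qquad b=\frac1{1000q},\qquad
\kappa=e^{-2ab}=e^{-1/(2000(k+2))}.
\]
Note that $\kappa$ does not depend on $a$. For $x\in\C^*$, define $\xi$ by
$|x|=e^{-b\xi}$. Then $|x|^{2a}=\kappa^\xi$ and $|x|^q=e^{-\xi/1000}$. For
$i\ge3$ and $\vs\in\C$, let
\[
V_i=(e^{bi}x)^iY_i,\qquad
U_i=|V_i|\,\big|2(e^{i/1000}x^q\vs-1)\big|^{bi}.
\]
Here $i$ is an index, so that $|V_i|=e^{bi(i-\xi)}|Y_i|$. The function
$\log U_i$ is plurisubharmonic.

Let $m>25$ be odd, and fix a linear map $H:(\C^2)^{11}\to\C^m$, any $22$ of whose
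components are linearly independent. Regard $V_i$ as an element of the factor of
$(\C^2)^{11}$ with index $i$ mod $11$, and put
\[
h^{(j)}=H\Big(\sum_{3\le i\le j}V_i\Big),\qquad
h=H\Big(\sum_{i\ge3}V_i\Big),\qquad Q=|x|^2\sum_{i\ge3}|V_i|^2 .
\]
The two series are used only on $M\times\C$, where they converge locally
uniformly by (\ref{att}). For $\tau\in\C^m$, define $G=(G_0,\dots,G_m)$ by
\[
G_0=\tau_1+\dots+\tau_m,\qquad G_l=\tau_l^2-1-h_l\quad(1\le l\le m).
\]
The variety we have in mind is $\{G=0\}$.

Treat $h\in\C^m$ for a moment as an independent variable. Since $m$ is odd,
there is $c_0\in(0,\vp)$ such that $|G(h,\tau)|\ge c_0$ whenever $|h|\le2c_0$.
For $Y\in\C^2$, define $v(h,\tau,Y)$ to be
\[
\log\big(c_0^{-2}|h|(|G|+|Y|)\big)\ \text{ if }|h|>c_0,\qquad
\log^+\big(c_0^{-2}|h|(|G|+|Y|)\big)\ \text{ if }|h|<2c_0 .
\]
The two expressions agree on the overlap, so $v$ is plurisubharmonic. If $v<0$,
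then $|h|\ge2c_0$ and $|Y|<\vp$. With $T\in\C^m$, put
\[
v_j(y,x,T,\vs)=\max\Big\{v(h^{(j)},T/x,Y_j),\ \
S\max_{3\le i\le j}\log U_i,\ \ -Sbj\Big\}.
\]
The first entry vanishes in a neighborhood of $\{x=0\}$, because
$h^{(j)}=O(|x|^3)$. So $v_j$ is plurisubharmonic everywhere. Also,
$|v_j|\lesssim j^2\Lambda^j$. Finally, let
\[
W=|x|^{2a}+\sum_{j\ge j_0}\frac{\kappa^j}{bj}\,[v_j]_{\varrho_j},\qquad
\varrho_j=e^{-Sbj}\Lambda^{-j}.
\]

The number $S$ will be fixed in Lemma~\ref{neg}, in terms of $k$ alone. Given
$S$, choose $s_0>0$ with $S\kappa^{s_0}/(1-\kappa)<1/2$, and put
$c_1=1/(20000(k+2)\log C_0)$. Take $a$, and then $L$, so large that (\ref{lam})
holds and
\begin{equation}\label{par}
\kappa\,e^{kSb}\Lambda^{k+1}<1,\qquad bs_0<c_1,\qquad c_1L\ge2 .
\end{equation}
None of this involves $m$. By the first inequality, $W$ is a plurisubharmonic
function of class $C^k$, with $C^k$ bounds independent of $j_0$. The next two
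lemmas say where it is small.

\begin{lem}\label{small}
Let $j_0$ be large. If $x\ne0$, $W\le\frac12|x|^{2a}$, and $u^2\le|x|^{q/2}$,
then
\[
\xi\ge j_0-s_0,\qquad \xi/2\le\nu(y)\le2\xi,\qquad|\arg(x^q\vs)|<\pi/4,\qquad
|\vs|\ge\tfrac25e^{-s_0/1000}.
\]
\end{lem}

\begin{proof}
The terms of $W$ with $j>\xi+s_0$ add up to more than $-\kappa^\xi/2$. So
$v_j<0$ for some $j$ with $j_0\le j\le\xi+s_0$; in particular, $\xi$ is large.
For this $j$ we have $|Y_j|<\vp$, whence $\nu\le2\xi$. We also have
$|h^{(j)}|\ge2c_0$, so $|V_i|\gtrsim1/\xi$ for some $i\le j$.

From (\ref{u}) and $u\le e^{-\xi/4000}$, we get
$\nu^*\ge2c_1L\xi\ge2\xi+c_1L\xi$. In particular, $|Y_i|<R$. If we had
$i\le\xi-1$, then $|V_i|\le Re^{-b(\xi-1)}$, which is too small. Hence
$\xi-1<i\le\xi+s_0$. Now $U_i<1$ forces $|e^{i/1000}x^q\vs-1|<3/5$, and this
gives the two assertions about $\vs$.

Moreover, $|Y_i|\gtrsim\xi^{-1}e^{-bs_0\xi}$. If $\nu<\xi/2$, then
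$|Y_\nu|\le\vp$, and (\ref{att}) with $\mu=\lfloor c_1\xi\rfloor$ gives
$|Y_i|\lesssim e^{-c_1\xi}$. This contradicts $bs_0<c_1$.
\end{proof}

Before the second lemma, we record that only eleven of the $V_i$ matter at any
one time. For $|\vs|\le2$, both $|V_i|$ and $U_i$ are at most
$\widetilde V_i=(6e^{(i-\xi)^+/1000})^{bi}|V_i|$. Since $6<e^2$,
\begin{equation}\label{low}
\widetilde V_i\le Re^{-bi(\xi-2-i)}\lesssim|x|^3\qquad
\text{if }3\le i\le\xi-5,\quad|Y_i|\le R.
\end{equation}
Now let $y\in M$, let $x$ be small, and suppose $Q\le1$. Put
$J=\lceil\xi\rceil+2$. Then $|Y_J|\le|x|^{-1}e^{-2bJ}\le|x|$, and (\ref{att})
gives
\begin{equation}\label{high}
|Y_{J+s}|\le|x|^{4^s},\qquad\widetilde V_{J+s}\le|x|^{4^s-(s+4)^2}\qquad(s\ge0).
\end{equation}
The last exponent is at least $15$ for $s\ge3$. Thus the sum of the
$\widetilde V_i$ over $i\notin(\xi-5,\xi+6)$ is $O(|x|^2)$. In particular, $h$
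and all $h^{(j)}$ are $O(1/|x|)$.

Let $\Gamma$ be the set of $(y,x,\tau,\vs)\in M\times\C^*\times\C^m\times\C$
with
\[
Q\le1,\qquad|G_l(h,\tau)|\le|x|^S\ \ (0\le l\le m),\qquad|\vs|=1,\qquad
|\arg(x^q\vs)|\le\tfrac1{100}.
\]
On $\Gamma$, $\tau=O(|x|^{-1/2})$ as $x\to0$. Also, $y\to K$ as $x\to0$, because
$|h|>2c_0$ there, while $h\to0$ uniformly on compact subsets of $M$.

\begin{lem}\label{neg}
Let $S$ be large, depending only on $k$, and let $j_0$ be large. Then
$W(y,x,x\tau,\vs)<0$ at all points of $\Gamma$ where $|x|$ is sufficiently
small.
\end{lem}

\begin{proof}
We bound $v_j$ on the ball of radius $\varrho_j$ about the given point. Primes
refer to a point of this ball. By (\ref{lip}), $|Y_i'-Y_i|\le e^{-Sbj}$ for
$i\le j$. Write $j=\xi+s$.

Suppose $s\le-6$. Then $|x'|\le e^{-b(j+5)}$, since $j\ge j_0$ is large. So
(\ref{low}) applies to all $i\le j$ throughout the ball. It gives $U_i'<1$ and
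$|h^{(j)\prime}|\lesssim j|x'|^3$, while $|G'|\lesssim|x'|^{-2}$. Hence $v_j=0$
on the ball.

Now suppose $s>-6$, and put $\delta=e^{-bj}\lesssim|x|$. For $i\le j$, the
coefficient of $Y_i$ in $V_i$ has modulus at most $\delta^{-|s|}$. Therefore
\begin{equation}\label{per}
|V_i'-V_i|\lesssim j\,\delta^{S-1-|s|},\qquad|T'/x'-\tau|\lesssim\delta^{S-2}.
\end{equation}
The factor multiplying $|V_i'|$ in $U_i'$ is at most
$(6e^{(i-\xi)^+/1000})^{bi}\le\delta^{-2-|s|/1000}$. For $\xi-5<i<\xi+6$, it is
at most $10^{-bi}\lesssim|x|^2$, because then $|e^{i/1000}x'^q\vs'-1|\le1/20$.

Take $S\ge100$. If $s>S/4$, these bounds give $v_j\le3Ssbj$ on the ball. If
$-6<s\le S/4$, then $\delta\approx|x|$, and (\ref{low})--(\ref{per}) give
$U_i'\lesssim\delta$ and $|h^{(j)\prime}|+|G'|\lesssim1/\delta$. So
$S\log U_i'\le-Sbj/2$ and $v_j\le3bj$.

There is one $j$ with $\log_2S\le s<\log_2S+1$. For this $j$ and large $S$,
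(\ref{high}) gives $|h-h^{(j)}|+|Y_j|\lesssim\delta^S$. By (\ref{per}),
$|G'|+|Y_j'|\lesssim\delta^{S/2}$. This forces $|h^{(j)\prime}|>2c_0$, so the
first expression for $v$ applies, and $v_j\le-Sbj/3$ on the ball.

Adding up, with $s$ running through a translate of $\mathbb Z$, we obtain
\[
\kappa^{-\xi}W\le1+\frac{3\kappa^{-6}}{1-\kappa}+3S\sum_{s>S/4}s\kappa^s
-\frac S3\,\kappa^{1+\log_2S}.
\]
Since $\kappa^{\log_2S}\ge S^{-1/2}$, the right-hand side is negative once $S$
is large in terms of $\kappa$.
\end{proof}

\bigskip

We can now define the domain. The coordinates on $\C^n$, $n=2L+m+3$, are
$Z=(y,x,T,t,w)$. Choose $R_1>1$ such that $|y|^2+|z_1z_2|^2<(R_1-1)^2$ on $B$.
We work on the ball $|Z|\le2R_1$. There, $\varphi=|Z|^2/(16R_1^2)$ satisfies
$i\partial\db\varphi\ge4i\partial\varphi\wedge\db\varphi$. With
$s_+=\max(s,0)$, set
\begin{align*}
\Psi&=C_2\big(u^2+(|Z|^2-R_1^2)_+^{k+1}\big)+W(y,x,T,\sigma)_+^{k+1}
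+|t^2-z_1^2z_2^2|^2+|w|^2,\\
\rho_0&=\Psi e^\varphi+\re(w\sigma)-C_1d\,e^{-\varphi},\\
\rho_1&=\tfrac12\Psi e^\varphi+\re(w\sigma)-2C_1d\,e^{-\varphi}.
\end{align*}
These functions are of class $C^k$. We claim that for large $C_1$, and then
large $C_2\ge1$, both independent of $j_0$,
\begin{equation}\label{psh}
i\partial\db\rho_0,\ i\partial\db\rho_1\ \gtrsim\ (\Psi+d)\,i\partial\db|Z|^2 .
\end{equation}

To see this, first replace $\sigma$ by the independent variable $\vs$. Then
$\re(w\vs)$ is pluriharmonic, and each summand $\psi$ of $\Psi$ has a
plurisubharmonic square root. That is,
$i\partial\db\psi\ge i\partial\psi\wedge\db\psi/(2\psi)$ where $\psi>0$. The
Cauchy--Schwarz inequality gives
\[
i\partial\db(\psi e^\varphi)\ge\psi e^\varphi
(i\partial\db\varphi-i\partial\varphi\wedge\db\varphi).
\]
Substituting $\vs=\sigma$ produces an error
$O(|\db\sigma|+|\partial\db\sigma|)$ in the complex Hessian. By (\ref{sig}) and
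(\ref{d}), this error is $O(d)$, uniformly in $C_1$, $C_2$, and $j_0$. In the
first case of (\ref{alt}), we have
$-i\partial\db d\ge i\partial d\wedge\db d/d$, and so
\[
i\partial\db(-d\,e^{-\varphi})\ge d\,e^{-\varphi}
(i\partial\db\varphi-2i\partial\varphi\wedge\db\varphi).
\]
A large $C_1$ therefore absorbs the error. In the second case, $d$, the error,
and the Hessian of $C_1d\,e^{-\varphi}$ are all $O(u^2)$, and a large $C_2$
absorbs them. This proves (\ref{psh}). We also take $C_2$ so large that
$\rho_1>0$ for $|Z|=2R_1$.

Let $E=\{\Psi=d=0\}$. On $E$ we have $y\in K$, $t=\pm z_1z_2$, $w=0$, and, by
Lemma~\ref{small}, $x=0$. So $\partial\rho_0/\partial w=\sigma/2\ne0$ on $E$.
Off $E$, $\rho_0$ is strictly plurisubharmonic and $\rho_0>\rho_1$. For almost
every real affine function $\lambda$, zero is a regular value of
$\rho_0+\lambda$: the exceptional $\lambda$ lie in the image of a $C^1$ map from
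$\mathbb R^{2n}$ to $\mathbb R^{2n+1}$. Add such a small $\lambda$ to $\rho_0$,
cutting it off inside a neighborhood of $E$ on whose closure $\nabla\rho_0\ne0$.
Then apply Whitney's approximation theorem, in the fine $C^k$ topology, on the
complement of $E$. We obtain a plurisubharmonic function $\rho\in C^k$, smooth
and strictly plurisubharmonic off $E$, with zero as a regular value, and with
$|\rho-\rho_0|\le\frac12(\rho_0-\rho_1)$. Thus, for some $c>0$,
\begin{equation}\label{rho}
\rho_1+c(\Psi+d)\le\rho\le2\Psi+\re(w\sigma)-cd .
\end{equation}

Put $\Omega=\{\rho<0\}$ and $\Omega_1=\{\rho_1<0\}$. Both are pseudoconvex and
relatively compact in the ball. The open set $\Omega$ has finitely many
components, with disjoint closures, and each satisfies (i). Each also satisfies
(ii). Indeed, $\{\rho\le0\}$ is convex with respect to plurisubharmonic
functions on a ball, and the sets $\{\rho<\delta\}$ supply the required
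neighborhoods. If (iii) holds for $\Omega$, then it holds for one of the
components. So we may ignore connectedness.

\bigskip

Next we construct $F$. For a small constant $c_2$, the inequality
$\Psi\le c_2|x|^{q/2}$ implies the hypotheses of Lemma~\ref{small} when $x\ne0$,
and hence $d\gtrsim2^{-\xi}$. So $\Psi+d\gtrsim e^{-\xi}=|x|^{1000q}$
everywhere. By (\ref{rho}), there is $c_3>0$ such that
\begin{equation}\label{ball}
\{Z':|Z'-Z|<2c_3|x|^{1000q}\}\subset\Omega_1\cap\{|x'-x|<|x|/2\},\qquad
Z\in\ovl\Omega,\ x\ne0 .
\end{equation}
Let $\chi$ be a smooth cutoff function on $\mathbb R$, equal to $1$ on
$(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. With $p=1000qk+1$ and a large
integer $N$, define on $\Omega_1\setminus\{x=0\}$
\[
F_0=\chi\Big(\frac\Psi{c_2|x|^{q/2}}\Big)\,x^p\Big(1-\frac w{x^q}\Big)^{-N}.
\]
On the support of the cutoff, Lemma~\ref{small} applies with $\vs=\sigma$. There
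we have $\re(w\sigma)<-\frac12\Psi+2C_1d$ and $d\lesssim2^{-\xi/4}$. The last
quantity is $o(|x|^q)$, and $\xi\ge j_0-s_0$. If $j_0$ is large, it follows that
\[
\Big|1-\frac w{x^q}\Big|\ge\frac{\re(x^q\sigma-w\sigma)}{|x^q\sigma|}
\ge\frac12+c\,\frac\Psi{|x|^q}.
\]
Thus $F_0$ is well defined and $F_0=O(|x|^p)$. Where the cutoff is not locally
constant, $\Psi\approx|x|^{q/2}$. Hence
$\db F_0=O(|x|^{(N-1)q/2-1})=O(|x|^N)$.

By H\"ormander's theorem [\ref{H}], the equation $\db F_1=x^{-N}\db F_0$ has a
square integrable solution on the bounded pseudoconvex open set
$\Omega_1\setminus\{x=0\}$. Put $F=F_0-x^NF_1$. At the center of a ball of
radius $\delta$, one has
$|F_1|\lesssim\delta^{-n}\|F_1\|_{L^2}+\delta\sup|\db F_1|$ (see [\ref{H-W}]).
So on the balls in (\ref{ball}), with their radii halved,
\begin{equation}\label{F}
F-F_0=O(|x|^{N'}),\qquad N'=N-1000qn .
\end{equation}
Take $N'\ge p$. Then $F$ is holomorphic and $O(|x|^p)$ on these balls. By
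Cauchy's estimates, its derivatives of order at most $k$ are $O(|x|)$ on
$\ovl\Omega\setminus\{x=0\}$. Extended by zero, $F$ belongs to $A^k(\Omega)$.

\bigskip

It remains to show that $F$ cannot be approximated. From here on, $x$ is small,
and $C$ denotes exponents that do {\em not\/} depend on $m$, $\ell$, or $N$,
while $C_m$ may depend on $m$ but not on $\ell$ or $N$. Let $\eta$ be a smooth
radial function on $\C$, equal to $0$ near $0$ and to $1$ outside the unit disc.
On $M\times\C^*\times\C^m$, put
\begin{gather*}
\eta_l=\eta(G_l/x^S),\qquad\varpi=\chi(Q),\qquad\psi_j=\chi(\xi-j),\\
\Theta=\frac{dz_1\wedge dz_2\wedge d\tau_1\wedge\dots\wedge d\tau_m}
{G_0G_1\cdots G_m}\wedge d\eta_1\wedge\dots\wedge d\eta_m .
\end{gather*}
(The letter $d$ now denotes the exterior derivative.) On $\{Q\le1\}$, the first
derivatives of $h$ and $Q$ along $M\times\C^*$ are $O(e^{C\xi})$. For the terms
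with $i\le J$, this follows from (\ref{lip}). For $i>J$, it follows from
Cauchy's estimates, since on $M_J$ the map $Y_i$ is a holomorphic function of
$Y_J$ bounded by $|Y_J|^{4^{i-J}}$. Also, for fixed $x$, the set $\{Q\le1\}$ is
compact in $M$ and has volume $O(e^{C\xi})$, by (\ref{high}) and (\ref{vol}).

The basic estimate is as follows. Let $\omega$ be a form of top degree obtained
by multiplying $\Theta$ by a function and four one-forms, all of size
$O(e^{C\xi})$. Suppose that $Q\le1$ and $|G_0|\gtrsim|x|^S$ on its support. Then
\begin{equation}\label{mass}
\int_{j\le\xi\le j+1}|\omega|\lesssim e^{C_mj},\qquad
\int_{j\le\xi\le j+1,\ Q\ge1/2}|\omega|\lesssim e^{(C-bm/2)j}.
\end{equation}
For the proof, expand the product. Every nonzero term contains all the
$d\bar\tau_l$, so at least $m-4$ of the factors $d\eta_l/G_l$, $l\ge1$,
contribute their $d\bar\tau_l$ component. This component is
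$O(|\tau_l||x|^{-2S})$ and is supported where $|G_l|\le|x|^S$. Using $G_l$ as a
variable, we see that its integral with respect to $\tau_l$ is
$O(|1+h_l|^{-1/2})$ if $|1+h_l|\ge1$. In any case, every component of
$d\eta_l/G_l$ is $O(e^{C\xi})$ and is supported on a set of $\tau_l$ of bounded
area. This gives the first bound.

Now let $Q\ge1/2$. The $V_i$ with $\xi-5<i<\xi+6$ lie in different factors of
$(\C^2)^{11}$, and the others are negligible. So $|\sum V_i|\gtrsim1/|x|$. By
the choice of $H$, all but at most $21$ of the $h_l$ satisfy
$|h_l|\gtrsim1/|x|$. Hence at least $m-25$ of the factors contribute
$O(|x|^{1/2})$ each, and the second bound follows. We fix $m$ so large that
$C-bm/2\le-1$ in each of the finitely many applications of (\ref{mass}) below.

Let $\beta\ge0$ be a smooth $2\pi$-periodic function, not identically zero,
supported within $1/100$ of $2\pi\mathbb Z$. Define closed one-forms
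\[
\beta_\pm=\beta(q\arg x\pm\pi\theta)\,d(q\arg x\pm\pi\theta).
\]
Suppose $(y,x,\tau)$ lies in the supports of $\varpi$,
$d\eta_0,\dots,d\eta_m$, and $\beta_\pm$. Then
$(y,x,\tau,e^{\pm i\pi\theta})\in\Gamma$, and $\chi_1(y)=1$. Fix a large integer
$\ell$. At the points
\[
Z_\pm(s)=(y,\ x,\ x\tau,\ \pm z_1z_2,\ -sx^q),\qquad1\le s\le\ell+1,
\]
we have $\sigma=e^{\pm i\pi\theta}$, and Lemma~\ref{neg} gives $\Psi=|w|^2$. By
(\ref{rho}), $\rho\le-\frac12|x|^q$ there. So balls of radius $c|x|^q$ about
these points lie in $\Omega$. On them, $\Psi\lesssim|x|^q$, so the cutoff in
$F_0$ equals $1$. For $g\in A(\Omega)$, define the holomorphic functions
\[
g_\pm(y,x,\tau)=\sum_{s=0}^\ell(-1)^s\binom\ell s\,g(Z_\pm(s+1)),
\]
and the form
\[
\omega(g)=d\eta_0\wedge\Theta\wedge\frac{dx}{x^{p+1}}\wedge
\frac{g_+\beta_+-g_-\beta_-}{z_1z_2}.
\]

There is no pole along $z_1z_2=0$. Indeed, where $|z_1z_2|$ is below a fixed
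constant, $\beta_+=\beta_-$ by (\ref{ends}), and $g_+-g_-$ is divisible by
$z_1z_2$. To estimate the quotient, let $\|g\|_x$ be the supremum, for fixed
$x$, of the absolute values of the sums defining $g_\pm$, when $t$ is allowed to
vary within $c|x|^q$ of $\pm z_1z_2$. The Schwarz lemma in the variable $t$
shows that the last factor of $\omega(g)$ is $O(e^{C\xi}\|g\|_x)$. The form
$\omega(g)$ is closed near the support of $\varpi$, because locally it is a sum
of products of a holomorphic form of top degree with closed one-forms. Set
\[
I_j(g)=\int_{M\times\C^*\times\C^m}\varpi\,\omega(g)\wedge d\psi_j .
\]

Fix a large $j_2$. For $j>j_2$, the form $(\psi_j-\psi_{j_2})\varpi\,\omega(g)$
has compact support. By Stokes' theorem,
\[
I_j(g)-I_{j_2}(g)=-\int(\psi_j-\psi_{j_2})\,\omega(g)\wedge d\varpi .
\]
Since $Q\ge1/2$ on the support of $d\varpi$, (\ref{mass}) yields
\begin{equation}\label{bdd}
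\sup_{j\ge j_2}|I_j(g)|\lesssim\sup_\Omega|g|,\qquad g\in A(\Omega).
\end{equation}
If $g\in A^\ell(\Omega)$, then $\|g\|_x=O(|x|^{q\ell})$. So for $\ell$ large in
terms of $m$, the first bound in (\ref{mass}) gives
\begin{equation}\label{zero}
\lim_{j\to\infty}I_j(g)=0,\qquad g\in A^\ell(\Omega).
\end{equation}

We now compute the limit for $g=F$. By (\ref{F}),
$F_\pm=c_4x^p+O(|x|^{N'})$, also when $t$ varies as above. Here
\[
c_4=\sum_{s=0}^\ell(-1)^s\binom\ell s(s+2)^{-N}>0,
\]
because $(s+2)^{-N}$ is completely monotone. For $N$ large, the error term
contributes $o(1)$ to $I_j(F)$. Hence
\[
I_j(F)=c_4\int\varpi\,d\eta_0\wedge\Theta\wedge\frac{dx}x\wedge
\frac{\beta_+-\beta_-}{z_1z_2}\wedge d\psi_j+o(1).
\]
The integrand lives near $K$. We may therefore multiply it by
$\varpi_0=\eta(2|z|/\vp)$, and replace $\theta$ in $\beta_\pm$ by
$\chi_1\theta+(1-\chi_1)(1-\alpha)$. By (\ref{ends}),
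$(\beta_+-\beta_-)/(z_1z_2)$ is then smooth wherever $z\ne0$. Integrate by
parts, moving $d$ from $\eta_0$ to $\varpi\varpi_0$. The term containing
$d\varpi$ is $o(1)$, by (\ref{mass}).

In the term containing $d\varpi_0$, the point $y$ lies in a compact subset of
$M_0$. There $z$ is a coordinate, $\varpi=1$, the modified $\theta$ equals
$1-\alpha$, and $h\to0$ uniformly as $j\to\infty$. So $\tau$ is close to
$\{\pm1\}^m$, and $\eta_0=1$. By Cauchy's formula, integration with respect to
$\tau$ gives $\pm(\pi i)^m$ times
\[
\sum_{\tau_l^2=1+h_l}\frac1{\tau_1\cdots\tau_m(\tau_1+\dots+\tau_m)}\
\longrightarrow\ \sum_{l=0}^m\binom ml\frac{(-1)^l}{m-2l}
=-\frac{m!}{2\prod_{l=0}^m(l-m/2)}\ne0 .
\]
The factor $(dx/x)\wedge d\psi_j$ uses up both differentials in $x$. So
$\beta_+-\beta_-$ may be replaced by
\[
-\pi\big(\beta(q\arg x+\pi\theta)+\beta(q\arg x-\pi\theta)\big)\,d\alpha .
\]
The remaining integral converges absolutely, uniformly in $j$, so we may replace
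the sum over $\tau$ by its limit. Integration with respect to $x$ then gives a
nonzero constant, independent of $z$ and $j$. We are left with
\begin{equation}\label{flux}
\int_{\C^2}\frac{dz_1\wedge dz_2}{z_1z_2}\wedge d\alpha\wedge d\varpi_0
=\pm4\pi^2,
\end{equation}
as one sees in the coordinates $\arg z_1$, $\arg z_2$, $\zeta(z)$, $|z|$. Thus
$I_j(F)$ has a nonzero limit. By (\ref{bdd}) and (\ref{zero}), $F$ is at positive
distance from $A^\ell(\Omega)$ in the sup-norm. The theorem is proved.

\bigskip

\begin{rem}
The passage from conjugate normals to transverse fields in [\ref{S-S}] is a
division problem in an algebra of holomorphic functions. The best known problem
of this kind for $A(\Omega)$ is Gleason's: is the ideal of functions vanishing
at an interior point generated by the coordinate functions centered there? The
answer is yes on strictly pseudoconvex domains, on pseudoconvex domains with
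real analytic boundary in $\C^2$ [\ref{F-O}], and on linearly convex domains
with $C^{1+\vp}$ boundary [\ref{L-W}]. Backlund and F\"allstr\"om [\ref{B-F}]
gave counterexamples. We know of no earlier one on a pseudoconvex domain with
$C^2$ boundary. Our construction, with the winding of $\sigma$ removed, gives
the following.
\end{rem}

\begin{pro}
For every $k\ge2$, there is a bounded domain $\Omega\ni0$ in some $\C^n$, with
$C^k$ boundary and satisfying (i) and (ii), such that the coordinate functions
generate the ideal of functions vanishing at $0$ neither in $A(\Omega)$ nor in
$H^\infty(\Omega)$.
\end{pro}

For the proof, take $\sigma\equiv1$, and omit the variable $t$ and the term
$|t^2-z_1^2z_2^2|^2$. The construction of $\Omega$ and $F$ is otherwise
unchanged. The case $s\le-6$ in the proof of Lemma~\ref{neg} applies to every
$j$ at the origin. So $\Psi(0)=0$, and $0\in\Omega$ by (\ref{rho}). We may again
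ignore connectedness: the closures of the other components are polynomially
convex and miss $0$, so the coordinates generate the unit ideal there.

Near the origin, $\nu=0$, so $F_0=0$ by Lemma~\ref{small}. By (\ref{F}), $F$
vanishes to order $N'$ at $0$. Suppose the coordinates generate the ideal in one
of the two algebras. By iteration, $F$ is then a linear combination of the
monomials of degree $N'$ in $Z$, with bounded holomorphic coefficients. Fix a
small $x>0$, and evaluate this identity at the points $(y,x,x\tau,-x^q)$ with
$(y,x,\tau,1)\in\Gamma$. These points lie in $\Omega$, and there
$F=2^{-N}x^p+O(x^{N'})$. Monomials of degree at most $4L$ in $y$ are
$O(x^{(N'-4L)/2})$ at these points.

To handle the other monomials, put $j=\lceil2\xi\rceil$ and
$\Phi(y)=(Y_0,f^j(y))$. We claim that $|y|\lesssim|\Phi(y)|$ for $|y|<R_1$,
uniformly in $j$. We may assume $|\Phi|<\vp$. Let $s=\max_{i<j+L}|Y_i|$. As for
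bounded orbits, (\ref{rec}) gives $s\le R/2$. Induction on $i$ then gives
$s\le\vp$. Hence $|Y_{i+1}|\le s/2$ for $i<j$, so that $s\le|\Phi|$, as claimed.

Now apply Skoda's theorem [\ref{Sk}], in this form: on a pseudoconvex domain in
$\C^{2L}$, a holomorphic function $g$ with $\int|g|^2|\Phi|^{-8L-2}<\infty$ can
be written as $\sum a_i\Phi_i$, where the $a_i$ are holomorphic and
$\int\sum|a_i|^2|\Phi|^{-8L}\le2\int|g|^2|\Phi|^{-8L-2}$. We use it on
$\{|y|<R_1\}$ for the monomials of degree $4L+1$. By (\ref{lip}), $\Phi$ is
bounded within distance $\Lambda^{-j-L}$ of $B$. So $a_i=O(e^{C\xi})$ on $B$. At
our points, $f^j(y)$ is smaller than any power of $x$, by (\ref{high}). Dividing
the identity for $F$ by $2^{-N}x^p$, we arrive at
\[
1=z_1g_1+z_2g_2+g_3,\qquad g_1,g_2=O(e^{C\xi}),\qquad g_3=O(x^{N'/2-C}),
\]
where the $g_i$ are holomorphic in $(y,\tau)$ near these points.

Consider, for this fixed $x$,
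\[
I(x)=\int_{M\times\C^m}\varpi\,d\eta_0\wedge\Theta\wedge\frac{d\alpha}{z_1z_2}.
\]
The estimates (\ref{mass}) hold for fixed $x$ as well, with the same proof. The
computation leading to (\ref{flux}) shows that $I(x)$ has a nonzero limit as
$x\to0$. On the other hand, insert the above expression for $1$ into the
integral. The contribution of $g_3$ tends to zero if $N$ is large. Modulo forms
of type $(1,0)$,
\[
(z_1g_1+z_2g_2)\frac{d\alpha}{z_1z_2}=
d\Big(\frac{(\alpha-1)g_1}{z_2}+\frac{\alpha g_2}{z_1}\Big).
\]
The function in parentheses is smooth and $O(e^{C\xi})$, since $|z|>\vp$ on the
support of the integrand. By Stokes' theorem and the second bound in
(\ref{mass}), this contribution also tends to zero, for $m$ large. So
$I(x)\to0$. This contradiction proves the proposition.

\newpage

\centerline{REFERENCES}

\begin{enumerate}
\item\label{As}
Patrice Assouad:\ Plongements lipschitziens dans $\mathbb R^n$, Bull.\ Soc.\
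Math.\ France {\bf 111} (1983), 429--448.

\item\label{B-F}
Ulf Backlund and Anders F\"allstr\"om:\ Counterexamples to the Gleason problem,
Ann.\ Scuola Norm.\ Sup.\ Pisa Cl.\ Sci.\ (4) {\bf 26} (1998), 595--603.

\item\label{D-F}
Klas Diederich and John Erik Forn\ae ss:\ A strange bounded smooth domain of
holomorphy, Bull.\ Amer.\ Math.\ Soc. {\bf 82} (1976), 74--76.

\item\label{Du}
Yun-Heng Du:\ Failure of bounded $\db$-solvability on pseudoconvex domains of
finite type, preprint, 2026, arXiv:2611.03127.

\item\label{F-F-W}
John Erik Forn\ae ss, Franc Forstneri\v c, and Erlend Forn\ae ss Wold:\
Holomorphic approximation: the legacy of Weierstrass, Runge, Oka--Weil, and
Mergelyan, in Advancements in Complex Analysis, Springer, 2020;
arXiv:1802.03924.

\item\label{F-N}
John Erik Forn\ae ss and Alexander Nagel:\ The Mergelyan property for weakly
pseudoconvex domains, Manuscripta Math. {\bf 22} (1977), 199--208.

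\item\label{F-O}
John Erik Forn\ae ss and Nils \O vrelid:\ Finitely generated ideals in
$A(\Omega)$, Ann.\ Inst.\ Fourier {\bf 33} (1983), 77--85.

\item\label{H}
Lars H\"ormander:\ $L^2$ estimates and existence theorems for the $\db$
operator, Acta Math. {\bf 113} (1965), 89--152.

\item\label{H-W}
Lars H\"ormander and John Wermer:\ Uniform approximation on compact sets in
$\C^n$, Math.\ Scand. {\bf 23} (1968), 5--21.

\item\label{Ka}
Eva Kallin:\ A nonlocal function algebra, Proc.\ Nat.\ Acad.\ Sci.\ U.S.A.
{\bf 49} (1963), 821--824.

\item\label{L-W}
Oscar Lemmers and Jan Wiegerinck:\ Solving the Gleason problem on linearly
convex domains, Math.\ Z. {\bf 240} (2002), 823--834.

\item\label{L}
Norman Levenberg:\ Approximation in $\C^N$, Surv.\ Approx.\ Theory {\bf 2}
(2006), 92--140.

\item\label{Mc}
Curt McMullen:\ Automorphisms of rational maps, in Holomorphic Functions and
Moduli I, MSRI Publications, vol.~10, Springer, 1988.

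\item\label{Si}
Nessim Sibony:\ Un exemple de domaine pseudoconvexe r\'egulier o\`u
l'\'equation $\db u=f$ n'admet pas de solution born\'ee pour $f$ born\'ee,
Invent.\ Math. {\bf 62} (1980), 235--242.

\item\label{Sk}
Henri Skoda:\ Application des techniques $L^2$ \`a la th\'eorie des id\'eaux
d'une alg\`ebre de fonctions holomorphes avec poids, Ann.\ Sci.\ \'Ecole Norm.\
Sup.\ (4) {\bf 5} (1972), 545--579.

\item\label{S-S}
Emil J.\ Straube and Marcel K.\ Sucheston:\ Plurisubharmonic defining
functions, good vector fields, and exactness of a certain one form, Monatsh.\
Math. {\bf 136} (2002), 249--258.

\item\label{We}
John Wermer:\ Polynomially convex hulls and analyticity, Ark.\ Mat. {\bf 20}
(1982), 129--135.

\item\label{Wh}
Hassler Whitney:\ A function not constant on a connected set of critical
points, Duke Math.\ J. {\bf 1} (1935), 514--517.
\end{enumerate}

\end{document}
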